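\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\poly}{n^{O(1)}}
\newcommand{\ipoly}{n^{-O(1)}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Polynomial mixing at discontinuous phase transitions]{Polynomial mixing of 2D Potts models\\ at discontinuous phase transitions}
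\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Swendsen--Wang dynamics for the critical $q$-state Potts model on an $n\times n$ box when $q>4$, so that the ordered and disordered phases coexist. On the torus the mixing time is exponential in $n$. Gheissari and Lubetzky showed, for large $q$, that it drops to at most $\exp(n^{o(1)})$ under free or monochromatic boundary conditions, $\exp(O(\sqrt{n\log n}))$ under order-disorder Dobrushin boundary conditions, and $\exp(n^{1/2+o(1)})$ on cylinders.

We prove that the mixing time is polynomial in $n$ in all of these cases, for every $q>4$ and uniformly in the positions of the Dobrushin points. The proof slides an interface across the box by local moves. It uses monotonicity and exponential decay within each phase, and needs neither a cluster expansion nor Ornstein--Zernike theory.
\end{abstract}

\maketitle

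\section{Introduction}

The $q$-state Potts model at inverse temperature $\beta$ gives a coloring $\sigma\in\{1,\dots,q\}^V$ of a graph $(V,E)$ probability proportional to $\exp(\beta\sum_{xy\in E}\mathbf 1\{\sigma_x=\sigma_y\})$. The Edwards--Sokal coupling~\cite{ES} relates it to the random cluster (FK) model with $p=1-e^{-\beta}$. On $\Z^2$ the phase transition occurs at $\beta_c=\log(1+\sqrt q)$~\cite{BD}. It is continuous for $q\le4$~\cite{DST} and discontinuous for $q>4$~\cite{DGHMT}; in the latter case a disordered phase coexists at $\beta_c$ with the $q$ ordered ones.

The Swendsen--Wang dynamics~\cite{SW} moves freely among the ordered phases, but not between order and disorder. Gheissari and Lubetzky~\cite{GLa} proved that at $\beta_c$ it needs time $\exp(cn)$ to mix on the $n\times n$ torus when $q>4$. For large $q$ they obtained $\tmix\le\exp(n^{o(1)})$ under free or monochromatic boundary conditions. In~\cite{GLb}, again for large $q$, they proved that alternating red and free boundary arcs keep the mixing time exponential, and gave stretched-exponential upper bounds for a single red arc and for cylinders (see Table~\ref{tab}). They predicted there that free and monochromatic boundary conditions give polynomial mixing, a conjecture that reappears in~\cite{GS}, and that their results extend to all $q>4$. The restriction to large $q$ came from the cluster expansion of~\cite{MMRS}. Dober, Glazman and Ott~\cite{DGO} have since shown, for all $q>4$, that a horizontal order-disorder interface converges to a Brownian bridge.

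The analogous problem for the low-temperature Ising model with plus boundary has a longer history. The bounds $\exp(n^{1/2+o(1)})$~\cite{Ma}, $\exp(n^{o(1)})$~\cite{MT} and $n^{O(\log n)}$~\cite{LMST} were recently superseded by the polynomial bound of Ganguly and Gheissari~\cite{GG}, which is the work closest to ours. They treat plus and diagonal Dobrushin boundary conditions, through a multiscale block dynamics built on the Ornstein--Zernike renewal structure of the Ising interface.

Here we prove polynomial mixing for the critical Potts model throughout the discontinuous regime, by a different method. Let $\Lambda_n=\{0,\dots,n\}^2$, with $n\ge2$, and call one of the colors red.

\begin{table}[t]
\begin{tabular}{lll}
\toprule
Boundary conditions & Earlier bound (large $q$) & Here (all $q>4$)\\
\midrule
Free or monochromatic & $\exp(n^{o(1)})$ \cite{GLa} & $n^{\Theta(1)}$\\
Dobrushin & $\exp(O(\sqrt{n\log n}))$ \cite{GLb} & $n^{\Theta(1)}$\\
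Cylindrical & $\exp(n^{1/2+o(1)})$ \cite{GLb} & $n^{\Theta(1)}$\\
\bottomrule
\end{tabular}
\medskip
\caption{Mixing times of the critical Swendsen--Wang dynamics.}\label{tab}
\end{table}

\begin{maintheorem}[Dobrushin b.c.]\label{thm:1}
For every integer $q>4$ there is $C(q)$ with the following property. For any arc of $\partial\Lambda_n$, the Swendsen--Wang dynamics on $\Lambda_n$ at $\beta_c(q)$, with red boundary conditions on that arc and free ones elsewhere, satisfies
\[\tmix\le n^{C}\,.\]
The arc may be empty or the whole boundary, so this includes free and monochromatic boundary conditions.
\end{maintheorem}

\begin{maintheorem}[Cylinders]\label{thm:2}
For every integer $q>4$ there is $C(q)$ such that $\tmix\le n^C$ also holds when two opposite sides of $\Lambda_n$ are identified and each of the other two sides is red or free.
\end{maintheorem}

A power of $n$ is the correct order of magnitude.

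\begin{maintheorem}[Lower bound]\label{thm:3}
In the settings of Theorems~\ref{thm:1} and~\ref{thm:2}, $\tmix\ge c(q)\,n/\log n$.
\end{maintheorem}

\begin{remark}
We prove the upper bounds by estimating the spectral gap of the FK Glauber dynamics. For that chain, Theorem~\ref{thm:1} holds for every real $q>4$. In Theorem~\ref{thm:2}, integrality of $q$ enters only through Proposition~\ref{prop:tube}.
\end{remark}

\begin{remark}
We do not determine the exponent of the mixing time, and our $C$ depends on $q$. Nor do we extend to all $q>4$ the exponential lower bound of~\cite{GLb} for alternating boundary arcs.
\end{remark}

The proof rests on two observations. First, an increasing eigenfunction $f$ with eigenvalue $-\lambda$ has Dirichlet form $O(\lambda)$ under \emph{every} FK measure that is more wired, or less wired, than the given one. Second, a typical interface can be moved up by one lattice step, a logarithmic piece at a time, through interfaces that are only polynomially less likely. Sliding an interface across the box therefore takes $f$ from its maximum to its minimum in polynomially many steps, each of size at most about $n^{C}\sqrt\lambda$.

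Several ingredients have precedents. Increasing eigenfunctions appear in~\cite{Na}, and the comparison of an interface with its translate goes back to~\cite{Ai,Hi}. As in~\cite{GG}, we enlarge domains one degree of freedom at a time and discard interfaces with defects of more than logarithmic size. Our interface weights are in the spirit of~\cite{Al}, and we rearrange interfaces by unfolding~\cite{HW} and by cyclic shifts~\cite{Sp}. For cylinders we use a chessboard estimate~\cite{FILS,KS}.

\section{Preliminaries}

Distances are measured in the $\ell^\infty$ norm $\|\cdot\|$, and $B(z,r)$ is the box of radius $r$ about $z$. We take $n$ large. The constants $c,C$, and those implicit in $O(\cdot)$, depend only on $q$ and on constants fixed earlier in the argument. In an identity, $\poly$ is a factor between $n^{-C}$ and $n^C$.

\subsection{The FK model}
We refer to~\cite{Gr} for the standard facts used below.

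\subsubsection*{Definition and monotonicity}
Fix $q>4$ and $p=\sqrt q/(1+\sqrt q)$. Let $D$ be a finite set of edges of $\Z^2$, and let $\xi$ be an edge configuration that is constant outside a finite set. The FK measure $\pi_D^\xi$ is supported on configurations $\omega$ equal to $\xi$ off $D$. It gives $\omega$ the weight $\sqrt q^{\,o(\omega)}q^{k(\omega)}$, where $o$ counts open edges of $D$ and $k$ counts clusters touching $D$. Edges in $D$ are \emph{active} and the others are \emph{frozen}. We write $\pi^1_D$ and $\pi^0_D$ when all frozen edges are open, resp.\ closed.

Given the other edges, an active edge $e$ is open with probability $c_e(\omega)$, which is $p$ if its endpoints are connected off $e$ and $1-p$ otherwise. Hence changing $m$ edges changes weights by at most $C^m$ (\emph{finite energy}). We use the FKG inequality, monotonicity in boundary conditions, the domain Markov property and self-duality without further comment.

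\subsubsection*{Exponential decay}
By~\cite{DGHMT}, connection probabilities decay exponentially in the infinite-volume free measure. By monotonicity and duality, for every finite $A$,
\begin{equation}\label{eq:decay}
\pi_A^1(\text{a given face is dual-connected to distance }r)\le Ce^{-cr}\,,
\end{equation}
and the same holds for open connections under $\pi^0_A$. Consequently $\pi_A^1$ and $\pi^1_{A'}$, and likewise $\pi_A^0$ and $\pi^0_{A'}$, can be coupled so that
\begin{equation}\label{eq:couple}
\P(\omega(e)\ne\omega'(e))\le Ce^{-c\dist(e,A\triangle A')}\qquad\text{for all }e\,.
\end{equation}
Indeed, we may assume $A'\subset A$. In a monotone coupling, reveal the dual clusters of $A\setminus A'$ in the sample of $\pi^1_A$. The two conditional laws of the unrevealed edges then coincide.

\subsubsection*{Trails and loops}
The midpoints of the four edges at a vertex $z$ are joined by four \emph{medial edges}. We orient these counterclockwise around $z$ and call $z$ their \emph{site}. A \emph{trail} $\eta$ is a sequence of distinct medial edges, each starting where the previous one ends, and $|\eta|$ is its length. An \emph{arc} is a consecutive part of a trail. We locate a medial edge by its site; the \emph{displacement} $X(\eta)$ is the last site minus the first.

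When a trail passes through the midpoint of an edge $e$, it either keeps its site or moves to the other endpoint of $e$. We say that it \emph{prescribes} $e$ to be closed in the first case and open in the second. Trails with no common medial edge never make conflicting prescriptions. Given two medial edges and a self-avoiding path between their sites, some trail runs from one to the other using only sites of that path. We call it a \emph{connector}.

A configuration $\omega$ partitions the medial edges into closed trails, its \emph{loops}, with open edges on their left and dual-open edges on their right. By Euler's formula, the FK weight of $\omega$ is proportional to $\sqrt q^{\,\#\text{loops}}$.

For a closed trail $\gamma$, let $A^+$ and $A^-$ be the sets of unprescribed edges on its left and on its right. Call $\gamma$ \emph{compatible} with $\nu=\pi^\xi_D$ if its prescriptions agree with the frozen edges, all frozen edges in $A^+$ are open, and all those in $A^-$ are closed. Write $\nu(\gamma)$ for the probability that $\gamma$ is a loop. Relative to $(\nu,\gamma)$, each edge has one of four \emph{types}: it is in $D\cap A^+$, in $D\cap A^-$, forced to be open, or forced to be closed.

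\begin{lemma}\label{lem:cond}
Let $\gamma$ be compatible with $\nu=\pi_D^\xi$.
\begin{enumerate}[(a)]
\item Under $\nu(\cdot\mid\gamma)$ the configurations on $D\cap A^+$ and $D\cap A^-$ are independent, with laws $\pi^1_{D\cap A^+}$ and $\pi^0_{D\cap A^-}$. In particular, for $r\ge2$ there is another loop of diameter at least $r$ with conditional probability at most $C|D|e^{-cr}$.
\item If $\nu'$ arises from $\nu$ by freezing edges of $A^+$ open and edges of $A^-$ closed, then $\nu'(\gamma)\ge\nu(\gamma)$.
\item If the types relative to two compatible pairs $(\nu,\gamma)$ and $(\nu',\gamma')$ agree off a set $\Delta$, then $\nu(\cdot\mid\gamma)$ and $\nu'(\cdot\mid\gamma')$ can be coupled to disagree at each edge $e$ with probability at most $Ce^{-c\dist(e,\Delta)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Loops on the left of $\gamma$ meet only those prescribed or frozen edges that are open, and loops on the right only closed ones. This gives (a), and (c) follows from~\eqref{eq:couple}. Freezing $S\subset D\cap A^+$ open multiplies $\nu(\gamma)$ by $\pi^1_{D\cap A^+}(S\text{ open})/\nu(S\text{ open})\ge1$. This and its dual give (b).
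\end{proof}

\subsection{Markov chain mixing times}
As usual, $\tmix$ is the first time at which the total variation distance from equilibrium is below $1/(2e)$ for every initial state; see~\cite{LP}.

\subsubsection*{Swendsen--Wang and Glauber dynamics}
A Swendsen--Wang step opens each monochromatic edge independently with probability $p$. It then gives each open cluster an independent uniform color, except that clusters attached to the red boundary stay red.

Let $\nabla_ef$ be the value of $f$ with $e$ open minus its value with $e$ closed. The continuous-time Glauber dynamics for $\nu=\pi^\xi_D$ has generator and Dirichlet form
\[
\cL_\nu f=\sum_{e\in D}(c_e(\omega)-\omega(e))\nabla_ef\,,\qquad
\cE_\nu(f)=-\nu(f\cL_\nu f)=p(1-p)\sum_{e\in D}\nu\big((\nabla_ef)^2\big)\,.
\]
Let $\pi$ be the FK measure on our box or cylinder, with the red vertices wired together, and let $\lambda$ be the spectral gap of $\cL_\pi$. Ullrich's comparison~\cite{Ul} shows that the Swendsen--Wang gap is at least $c\lambda/n^2$; see~\cite[\S2.2]{GLb} for the contraction of the red boundary. Thus $\tmix\le Cn^4/\lambda$, and for Theorems~\ref{thm:1}--\ref{thm:2} it suffices to prove
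\begin{equation}\label{eq:goal}
\lambda\ge\ipoly\,.
\end{equation}

\subsubsection*{Canonical paths}
For any FK measure $\nu$ and any box $B$ of radius $r\ge1$,
\begin{equation}\label{eq:local}
\nu\Big(\big(f-\nu(f\mid\omega|_{B^c})\big)^2\Big)\le e^{Cr}\cE_\nu(f)\,.
\end{equation}
To see this, order the edges of $B$ lexicographically. An initial segment of this order shares $O(r)$ vertices with the remaining edges and the exterior of $B$. So the conditional measure on $B$ is within a factor $e^{Cr}$ of a product measure on the segment and its complement. The paths that update edges in this order therefore have congestion at most $e^{Cr}$.

\section{Consequences of exponential decay}

The aim of this section is Proposition~\ref{prop:family}, which supplies the interfaces that we will slide.

\subsection{Interface weights}
The next lemma replaces the cluster expansion.

\begin{lemma}\label{lem:w}
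There is a positive function $w$ on finite sets of medial edges, invariant under the symmetries of $\Z^2$, such that $w(\emptyset)=1$ and
\begin{align}
|\log w(S\cup S')-\log w(S)|&\le C|S'|\,,\label{eq:w1}\\
|\log w(S\cup S')-\log w(S)-\log w(S')|&\le C|S'|e^{-c\dist(S,S')}\,.\label{eq:w2}
\end{align}
Moreover:
\begin{enumerate}[(a)]
\item If $\gamma$ is a clockwise closed trail, then $\pi^1_D(\gamma)\to\sqrt q\,w(\gamma)$ as $D$ exhausts the lattice.
\item If $\gamma,\gamma'$ are compatible with $\nu$ and coincide outside a rectangle $Q$ at distance $r$ from the frozen edges, then
\[\Big|\log\frac{\nu(\gamma)}{\nu(\gamma')}-\log\frac{w(\gamma)}{w(\gamma')}\Big|\le C|Q|e^{-cr}\,.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Give the edges i.i.d.\ uniform labels, and let $U_e$ be the set of edges whose label is at most that of $e$. For $e\in A$ put
\[g^+(e,A)=-\E\log\pi^1_{A\cap U_e}(\omega(e)=1)\,,\qquad g^-(e,A)=-\E\log\pi^0_{A\cap U_e}(\omega(e)=0)\,.\]
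These are bounded. By~\eqref{eq:couple}, they change by at most $Ce^{-c\dist(e,A\triangle A')}$ when $A$ is replaced by $A'$, so they extend to infinite $A$. When $A$ is the whole lattice, symmetry and self-duality show that both equal a single constant $\bar g$. By the chain rule, $\pi^1_A(\text{all open})=\exp(-\sum_{e\in A}g^+(e,A))$, and dually for $g^-$.

For a closed trail $\gamma$, let $g_D(e,\gamma)=g^\pm(e,D\cap A^\pm)$ if $e\in D\cap A^\pm$, and $g_D(e,\gamma)=0$ otherwise. Consider the configuration that contains $\gamma$, is open on $A^+$ and is closed on $A^-$. All its other loops have length four, so its weight is proportional to $q^{-|\gamma|/8}$. By Lemma~\ref{lem:cond}(a), for $\gamma$ compatible with $\nu=\pi^\xi_D$,
\begin{equation}\label{eq:formula}
\nu(\gamma)=Z_\nu^{-1}\,q^{-|\gamma|/8}\exp\sum_{e}g_D(e,\gamma)\,.
\end{equation}

Let $G(e,\gamma)=g_D(e,\gamma)-\bar g$ with $D$ the whole lattice, and let $G(e,\emptyset)=0$. Suppose two closed trails coincide in $B(e,r)$. If they meet $B(e,r/2)$, their left and right sides coincide in $B(e,r-1)$. If not, both values of $G$ are exponentially small in $r$. Hence $G(e,\cdot)$ is $C$-Lipschitz for the metric $\delta_e(S,S')=e^{-c\dist(e,S\triangle S')}$. Extend it to all finite sets by $G(e,S)=\inf_\gamma\{G(e,\gamma)+C\delta_e(S,\gamma)\}$, the infimum being over closed trails and the empty set. Define
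\[w(S)=q^{-|S|/8}\exp\sum_eG(e,S)\,.\]

The Lipschitz bound gives~\eqref{eq:w1}. It also bounds $|G(e,S\cup S')-G(e,S)-G(e,S')|$ by $Ce^{-c\max\{\dist(e,S),\dist(e,S')\}}$, which gives~\eqref{eq:w2}. For (a), the configuration above has $\sqrt q\,q^{-|\gamma|/8}$ times the weight of the all-open one, so
\[\pi^1_D(\gamma)=\sqrt q\,q^{-|\gamma|/8}\exp\sum_{e\in D}\big(g_D(e,\gamma)-g^+(e,D)\big)\,,\]
and dominated convergence applies. For (b), use~\eqref{eq:formula}. Within distance $r/2$ of $Q$ we have $g_D=\bar g+G+O(e^{-cr})$. Farther away, replacing $\gamma$ by $\gamma'$ changes $g_D$ and $G$ by $O(e^{-c\dist(e,Q)})$.
\end{proof}

Fix $R=\lceil C\log n\rceil$ so large that the right-hand sides of~\eqref{eq:w2} and of (b) are at most $1$ for distances at least $R$ and sets of size at most $n^{12}$.

\subsection{Interfaces in rectangles}

\begin{definition}
A \emph{bridge} is a trail that starts at the midpoint of the edge west of its first site, ends at the midpoint of the edge east of its last site, and stays in the columns between these two sites. Bridges are taken up to translation unless we say that they are \emph{placed}.
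\end{definition}

Bridges can be concatenated. Every $X$ with $X_1\ge0$ is the displacement of a \emph{monotone} bridge, one that follows a monotone lattice path.

Let $x,y$ be sites with $0\le y_1-x_1\le n^5$, and let $H\le n^5$. Let $\cB_H^{x,y}$ be the set of placed bridges from $x$ to $y$ within the rows $[-H,H]$, and put $P=[x_1-R,y_1+R]\times[-H-R,H+R]$. Define a Dobrushin measure $\pi_H^{x,y}$ as follows. The edges inside $P$ are active. An edge leaving $P$ is closed if it leaves through the bottom, through the left side below row $x_2$, or through the right side below row $y_2$. All other edges are open.

Prolong $\eta\in\cB_H^{x,y}$ by straight segments to the sides of $P$, and close it around the outside of the closed edges. This gives a compatible closed trail $\bar\eta$. By Lemma~\ref{lem:w},
\begin{equation}\label{eq:rect}
\pi_H^{x,y}(\bar\eta)=\poly\,w(\eta)/Z_H^{x,y}\qquad\text{for all }\eta\in\cB_H^{x,y}\,,
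\end{equation}
where $Z_H^{x,y}$ does not depend on $\eta$. We next show that keeping the interface away from the walls has only a polynomial cost.

\begin{lemma}\label{lem:collar}
Let $Q$ be a rectangle with $m$ columns and $h$ rows whose edges are active, and let $k\le h/20$. Suppose the edges leaving $Q$ through its bottom are frozen closed. Given any configuration outside $Q$, there is a dual left-right crossing of $Q$ between its rows $k$ and $2k$ with probability at least $e^{-Ck(1+m/h)}(1-Cme^{-ck})$. The dual statement holds for open crossings next to a wired side.
\end{lemma}

\begin{proof}
Let $\cA$ be the crossing event. On the bottom $j$ rows of $Q$, let $\nu_j$ be the measure with free bottom and the other three sides wired, and let $\nu_j^0$ be the free measure. Let $Y_j$ be the ratio of their partition functions, so that $|\log Y_j|\le C(m+h)$. By telescoping, some $j\in[h/2,h]$ has $Y_{j-2k}/Y_j\ge e^{-Ck(1+m/h)}$. Since $\cA$ is decreasing, it suffices to bound $\nu_j(\cA)$ from below.

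Let $F$ be the event that all edges touching the bottom $2k$ rows are closed. Then $\nu_j(F)/\nu_j^0(F)=e^{O(k)}Y_{j-2k}/Y_j$. The density $d\nu_j/d\nu_j^0$ is increasing. Hence so is its conditional expectation under $\nu^0_j$ given those edges, which is therefore smallest on $F$. Thus $\nu_j(\cA)\ge\nu_j^0(\cA)\,\nu_j(F)/\nu_j^0(F)$. Finally, $\nu_j^0(\cA)\ge1-Cme^{-ck}$ by~\eqref{eq:decay}.
\end{proof}

\begin{lemma}\label{lem:walls}
If $y_1-x_1$ and $H$ are of order $n$, and $|x_2|,|y_2|\le H/2$, then
\[\sum_{\eta\in\cB_H^{x,y}}\pi_H^{x,y}(\bar\eta)\ge\ipoly\,.\]
\end{lemma}

\begin{proof}
The boundary of $P$ consists of three free segments and three wired ones. Next to each segment take a rectangle with sides of order $n$. Choose those of the wired segments disjoint from the $4R$-collars of the free segments.

By Lemma~\ref{lem:collar} with $k=2R$ and FKG, with probability $\ipoly$ each free segment has a dual crossing alongside it, at distance between $2R$ and $4R$. Given the three free collars, the same holds for open crossings alongside the wired segments. By finite energy we may also impose the prescriptions of a straight trail across the first $4R$ columns of $P$ in row $x_2$, and across the last $4R$ columns in row $y_2$. This destroys none of the six crossings.

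The loop entering $P$ in row $x_2$ is now confined between an open path and a dual path. Apart from the two straight stretches, these stay at distance greater than $R$ from the boundary of $P$. So the loop has the form $\bar\eta$.
\end{proof}

\begin{lemma}\label{lem:apriori}
There is $c_0>0$ such that for all $X$ and $L\ge2$, the bridges of displacement $X$ and length at most $L$ have total weight at most $L^Ce^{-c_0\|X\|}$.
\end{lemma}

\begin{proof}
Let $b$ be this total weight and $r=\lceil C\log L\rceil$. Concatenate $m$ such bridges, separated by straight segments spanning $r$ columns. Form a second chain of $m$ bridges in the same way, rotate it by $180^\circ$, and place it below the first. A vertical offset depending only on $L$ keeps the chains at distance $r$. Joining their ends gives a clockwise closed trail through a fixed medial edge, of diameter at least $m\|X\|$, which determines the $2m$ bridges.

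By~\eqref{eq:w1}--\eqref{eq:w2}, its weight is at least $e^{-Cmr-O_L(1)}$ times the product of their weights. Lemma~\ref{lem:w}(a) and~\eqref{eq:decay} now give $b^{2m}\le e^{Cmr+O_L(1)}e^{-cm\|X\|}$. Let $m\to\infty$.
\end{proof}

\subsection{Cutting and rearranging bridges}
Let $N=300n$ and $c_1=c_0/6$, and put $V(t)=\min\{K_0(t-N),\,c_1(t-N)\}$ for a large constant $K_0$. For $\theta\in[0,2]$ and $u=(1,\theta)$, define a probability measure on bridges by
\[\P_\theta(\eta)\propto w(\eta)\exp\big(V(u\cdot X(\eta))-|\eta|/n^2\big)\,.\]
The function $V$ keeps $u\cdot X$ of order $n$ while rewarding any increase of it, and $\theta$ will control the slope of $X$.

A straight bridge of displacement $(N,0)$ shows that the normalizing constant is at least $e^{-CN}$. Also $V(u\cdot X)\le c_0\|X\|/2$. By Lemma~\ref{lem:apriori}, $\P_\theta$ is well defined and continuous in $\theta$, and for $K_0$ large, with probability $1-e^{-n}$,
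\begin{equation}\label{eq:size}
|\eta|\le n^4\,,\qquad\|X(\eta)\|\le Cn\,,\qquad u\cdot X(\eta)\ge N/2\,.
\end{equation}
In the setting of Lemma~\ref{lem:walls}, all bridges in $\cB_H^{x,y}$ have length $O(n^2)$. So that lemma and~\eqref{eq:rect} give
\begin{equation}\label{eq:dom}
\pi_H^{x,y}(\bar\eta)\ge\ipoly\,\P_\theta(\eta)\qquad\text{for all }\eta\in\cB_H^{x,y}\,.
\end{equation}

Call $\eta$ \emph{$\rho$-good} if it satisfies~\eqref{eq:size} and every arc of $\eta$, with displacement $y$, has diameter at most $\kappa\|y\|+\rho$. Here $\kappa=\kappa(q)\ge1$ is a constant fixed in the next proof.

\begin{lemma}\label{lem:good}
For every $K$ there is $\rho=O(\log n)$ such that $\P_\theta(\eta\text{ is $\rho$-good})\ge1-n^{-K}$ for all $\theta$.
\end{lemma}

\begin{proof}
Suppose~\eqref{eq:size} holds but some arc violates the bound. Let $r=\|y\|$ and let $B$ be the box of radius $r$ about the start of that arc. Between its first and last visits to $B$, the bridge makes an excursion outside $B$ of diameter at least $t=(\kappa r+\rho)/2-r-1$. Replace the part of $\eta$ between these visits by a connector along a monotone path in $B$. This gives a bridge $\eta'$ with the same endpoints $x,y'$ and with $|\eta'|\le|\eta|+O(r+1)$.

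In a configuration containing the loop $\bar\eta$, impose the $O(r+1)$ prescriptions of the connector. Then $\bar\eta'$ is a loop. The excursion shares no medial edge with it, so it survives as part of another loop. For fixed $B$ and $\eta'$, finite energy and Lemma~\ref{lem:cond}(a) give, with $H=n^5$,
\[\sum_{\eta\mapsto\eta'}\pi_H^{x,y'}(\bar\eta)\le\poly e^{Cr-ct}\,\pi_H^{x,y'}(\bar\eta')\,.\]
By~\eqref{eq:rect}, the same inequality holds for $\P_\theta$. Choose $\kappa$ so that $Cr-ct\le-c\rho/2+O(1)$, and sum over $\eta'$ and the $\poly$ boxes $B$.
\end{proof}

Let $B_1,\dots,B_m$ be disjoint boxes of radius $O(\log n)$ visited by a bridge, with $m=O(1)$. Suppose the time intervals between the first and last visits to each box are disjoint. We call the arcs that remain after deleting these intervals the \emph{cores}.

\begin{lemma}\label{lem:cores}
Fix the endpoints, the boxes, and cores $\alpha_1,\alpha_2,\dots$ at mutual distances at least $R$. The bridges of length at most $n^4$ with these data have total weight at most $\poly\prod_iw(\alpha_i)$.
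\end{lemma}

\begin{proof}
The data determine the first and last medial edge in each box. Join these by connectors along monotone paths, to obtain a bridge $\eta^0$. The events that $\bar\eta$ is a loop, for the bridges $\eta$ in question, are disjoint. On each of them, changing $O(\log n)$ fixed edges makes $\bar\eta^0$ a loop. By finite energy and~\eqref{eq:rect}, the total weight is at most $\poly w(\eta^0)$. Now apply~\eqref{eq:w1}--\eqref{eq:w2}.
\end{proof}

Call a path \emph{$d$-forward} if it goes neither more than $d$ columns left of its start nor more than $d$ columns right of its end. Rotations map trails to trails, and reflections do so after reversing the direction. Composing a reflection with the half-turn, we see that every lattice symmetry $\sigma$ induces a weight-preserving bijection of trails that multiplies displacements by $\sigma$. The image of a trail is $d$-forward exactly when $\sigma$ applied to its path of sites is.

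\begin{lemma}\label{lem:cut}
Let $\rho,d=O(\log n)$ and $m=O(1)$. Suppose each $\rho$-good bridge $\eta$ in some family is divided into $m$ arcs, and the $i$-th arc, of displacement $y^i$, is assigned a symmetry $\sigma_i$ that makes it $d$-forward. Then there is a map from $\eta$ to bridges $(\zeta_1,\dots,\zeta_m)$ such that
\[X(\zeta_i)=\sigma_iy^i+O(\log n)\,,\qquad\sum_i|\zeta_i|\le|\eta|+O(\log n)\,,\qquad\sum_{\eta\mapsto(\zeta_i)}w(\eta)\le\poly\prod_iw(\zeta_i)\,.\]
If $\sigma_i$ is the identity, then $\zeta_i$ is within Hausdorff distance $O(\log n)$ of the $i$-th arc, and its endpoints are within $O(\log n)$ of those of the arc.
\end{lemma}

\begin{proof}
Start with $r=2(\kappa R+\rho+d)$, and take the endpoints of the arcs as centers. As long as two centers are within $20\kappa r$ of each other, discard one and multiply $r$ by $50\kappa$. In the end $r=O(\log n)$, the centers are $20\kappa r$ apart, and each endpoint is within $r/2$ of a center. Consider the boxes of radius $r$ about the centers.

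By goodness, between its first and last visits to a box, $\eta$ stays within $4\kappa r$ of the center. So these time intervals are disjoint. Each core lies in a single arc, and each arc contains at most one core. Between two points of different cores, $\eta$ passes an endpoint of an arc, which is at distance at least $r/2$ from both. Hence the cores are at mutual distances at least $R$, again by goodness.

An arc without a core has diameter $O(\log n)$; let $\zeta_i$ be a one-site bridge in that case. Otherwise, apply $\sigma_i$. Extend the core by connectors along monotone paths inside its two boxes, back to the site $d$ columns left of the start of the arc, and on to the site $d$ columns right of its end. The core avoids the boxes and the arc is $d$-forward, so this gives a bridge $\zeta_i$.

The $\zeta_i$ determine the cores, the boxes and $X(\eta)$ up to $\poly$ choices. Lemma~\ref{lem:cores} and~\eqref{eq:w1} complete the proof.
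\end{proof}

Conversely, we can \emph{glue} $O(1)$ bridges in any order, by inserting monotone bridges of length $O(\log n)$ that each span at least $R$ columns. By~\eqref{eq:w1}--\eqref{eq:w2}, the result has weight $\poly$ times the product of the weights. It determines the constituents up to $\poly$ choices. Since $V$ is Lipschitz with slope at least $c_1$, a family $\cA$ as in Lemma~\ref{lem:cut} therefore satisfies
\begin{equation}\label{eq:gain}
\P_\theta(\cA)\le\poly e^{-c_1g}\qquad\text{if}\qquad\sum_iu\cdot(\sigma_iy^i-y^i)\ge g\ge0\ \text{ throughout }\cA\,.
\end{equation}

\begin{lemma}\label{lem:directed}
There are $\rho,d=O(\log n)$ such that for every $\theta$, with $\P_\theta$-probability at least $0.9$, the bridge is $\rho$-good and the displacement $y$ of each of its arcs satisfies
\begin{equation}\label{eq:directed}
y_1\ge-d\,,\qquad y_1+y_2\ge-d\,.
\end{equation}
Moreover, $\P_2(X_2\ge X_1-d)\ge0.9$.
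\end{lemma}

\begin{proof}
Take $\rho$ from Lemma~\ref{lem:good} with $K=1$. We apply~\eqref{eq:gain} four times. Each time we transform one arc, keep the parts before and after it, and discard an event of probability $o(1)$.

First choose the arc with the smallest $y_1$. It stays between its two end columns, and the parts before and after it are $0$-forward. Changing the sign of $y_1$ gains $2|y_1|$. Hence all arcs have $y_1\ge-d_1$ for some $d_1=O(\log n)$. In particular they are all $d_1$-forward.

Next suppose some arc has $y_1+y_2\le-g$, with $g\ge4d_1$. Its sub-arc of greatest descent stays between its two end rows, and its displacement $y'$ has $y'_1+y'_2\le-g+2d_1$. The rotation $y'\mapsto(-y'_2,y'_1)$ makes this sub-arc $0$-forward and gains
\[-(y'_1+y'_2)+\theta(y'_1-y'_2)\ge g-2d_1\,.\]
This proves~\eqref{eq:directed}.

Finally let $\theta=2$. Changing the sign of $y_2$ in a descending arc gains $4|y_2|$, so all arcs have $y_2\ge-O(\log n)$. Exchanging the coordinates then makes the whole bridge $O(\log n)$-forward, and gains $X_1-X_2$.
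\end{proof}

\subsection{Interfaces through two marked points}
Let $a,b\in\partial\Lambda_n$ satisfy $b-a=\ell(1,s)$ with $\ell\ge1$ and $0\le s\le1$. Call the vertices of the clockwise arc from $a$ to $b$ \emph{wired}, and the other boundary vertices \emph{free}. Say that a vertex is \emph{above} (resp.\ \emph{below}) a placed bridge if it is at least four rows higher (resp.\ lower) than every site of the bridge within four columns of it.

\begin{proposition}\label{prop:family}
There are $\theta$, $\rho=O(\log n)$ and a set $\cG$ of $\rho$-good bridges with $\P_\theta(\cG)\ge\ipoly$ such that the following holds. Each $\eta\in\cG$ can be placed within distance $O(n)$ of $\Lambda_n$ so that it starts left of column $-n$ and ends right of column $2n$. Outside the $O(\log n)$-neighborhoods of $a$ and $b$, all wired vertices are then above $\eta$ and all free vertices are below $\eta$. The constants are uniform in $a,b$.
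\end{proposition}

\begin{proof}
Put $\chi(y)=y_2-sy_1$ and $\psi(y)=2y_1+y_2$.

\emph{Step 1: the choice of $\theta$.} Let $d$ be as in Lemma~\ref{lem:directed}. The closed sets
\[\{\theta:\P_\theta(\chi(X)\le0)\ge\tfrac12\}\qquad\text{and}\qquad\{\theta:\P_\theta(\chi(X)\ge-d)\ge\tfrac12\}\]
cover $[0,2]$. The first contains $0$ by symmetry, and the second contains $2$ by Lemma~\ref{lem:directed}. Fix $\theta$ in their intersection. With probability at least $0.16$, two independent samples $\eta^-,\eta^+$ are good and satisfy~\eqref{eq:directed}, with $\chi(X(\eta^-))\le0$ and $\chi(X(\eta^+))\ge-d$. We work on this event.

\emph{Step 2: rearranging the paths of sites.} Every path in this step is a concatenation of $O(1)$ translated arcs of $\eta^\pm$. So each of its arcs satisfies~\eqref{eq:directed} with $O(d)$ in place of $d$, and hence
\begin{equation}\label{eq:cone}
\|y\|\le\psi(y)+O(\log n)\,.
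\end{equation}
A \emph{cyclic shift} cuts a path in two and exchanges the parts. We use three facts.
\begin{enumerate}[(i)]
\item If the total increment of $\chi$ is at least $-O(\log n)$, then after a cyclic shift at a minimum of $\chi$, the path keeps $\chi\ge-O(\log n)$ relative to its start. The same holds with the signs reversed.
\item Let $Y=t(1,s)$ with $t>0$. Suppose that among the arcs with $\psi$-increment $\psi(Y)+O(1)$, one has $\chi$-increment at most $O(\log n)$ and one has $\chi$-increment at least $-O(\log n)$. Then some arc has displacement $Y+O(\log n)$. Indeed, as we slide the arc along the path, its $\chi$-increment changes by $O(\log n)$ per unit of $\psi$, by~\eqref{eq:cone}.
\item If a path has displacement $t(1,s)+O(\log n)$ and $0<t'\le t-n$, then some cyclic shift of it begins with an arc of displacement $t'(1,s)+O(\log n)$. To see this, apply (ii) to two consecutive copies of the path, using arcs that start at a maximum and at a minimum of $\chi$ in the first copy.
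\end{enumerate}

By (i), shift $\eta^-$ so that $\chi\le O(\log n)$ along it, and shift $\eta^+$ so that $\chi\ge-O(\log n)$ along it. Let $\alpha$ be an initial arc of $\eta^-$ and $\beta$ a final arc of $\eta^+$, each with $u$-increment $N/4+O(1)$. The \emph{first path} is $\alpha$ followed by $\eta^+\setminus\beta$. The \emph{second path} is $\beta$ followed by $\eta^-\setminus\alpha$. Up to $O(1)$, their $u$-increments equal those of $\eta^+$ and $\eta^-$.

By~\eqref{eq:size} and~\eqref{eq:cone}, each of the two parts of the first path has $\psi$-increment at least $N/12-O(\log n)>24n$. Applying (ii) to their initial arcs, we find in the first path an arc of displacement $8n(1,s)+O(\log n)$.

Let $I_0=[a_1-3n,a_1]$ and $I_{21}=[b_1,b_1+3n]$, and divide $[a_1,b_1]$ into equal intervals $I_1,\dots,I_{20}$. Let $L=C'\log n$. The number of cuts we make does not depend on $C'$, so we may take $L$ much larger than $R$ and all the errors written $O(\log n)$ in Steps~2 and~3. By repeated use of (iii), split off from the arc just found paths $P_0,\dots,P_{21}$, where $P_i$ has displacement $(|I_i|-2L)(1,s)+O(\log n)$. If $\ell\le40L$, omit $P_1,\dots,P_{20}$.

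Let $\mathsf l$ be the line through $a$ and $b$. Assign each $P_i$ a side of $\mathsf l$.
\begin{itemize}
\item For $1\le i\le20$, choose the upper side if $\mathsf l$ has height at most $n/2$ at the left end of $I_i$, and the lower side otherwise.
\item For $i=0$, choose the lower side if $a_2\le n/2$, and the upper side otherwise.
\item For $i=21$, use the rule for $i=0$ with $b$ in place of $a$.
\end{itemize}
By (i), shift each $P_i$ so that it stays on the assigned side of its own chord, up to $O(\log n)$.

\emph{Step 3: gluing and placing.} Apply Lemma~\ref{lem:cut} to $\eta^\pm$, with all the cuts of Step~2 and no symmetries. Glue the pieces of each $P_i$ into a bridge $\tilde P_i$, which follows $P_i$ within $O(\log n)$. Place $\tilde P_i$ so that it starts $L$ columns after the left end of $I_i$, at vertical distance $L$ from $\mathsf l$ on the assigned side (rounding to the lattice). It then stays at least $L/2$ from the ends of $I_i$, and at least $L/2$ to that side of $\mathsf l$ vertically.

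Glue the $\tilde P_i$ in these positions, and glue the remaining pieces of the first path after $\tilde P_{21}$. Call the result $\zeta$. Glue the pieces of the second path into a bridge $\zeta'$.

The bridge $\zeta$ starts left of column $-n$ and ends right of column $2n$. Let $z\in\partial\Lambda_n$ be within four columns of a site of $\zeta$, and at distance at least a large multiple of $L$ from $a$ and $b$. We check that $z$ is on the correct side of that site. There are four cases.
\begin{itemize}
\item The site is on the part from $\tilde P_1$ to $\tilde P_{20}$. By~\eqref{eq:cone} each of these pieces has diameter less than $n/5$. By our choice of sides, this part lies in $[a_1+L/2,b_1-L/2]\times[L/2,n-L/2]$. So $z$ is either a wired vertex of the top side or a free vertex of the bottom side, as required.
\item The site is on $\tilde P_0$. Then $z_1<a_1$, so $a$ is on the bottom or top side. In the first case $z$ is wired and $\tilde P_0$ lies below row $-L/2$. In the second case $s=0$, $z$ is free, and $\tilde P_0$ lies above row $n+L/2$.
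\item The site is on $\tilde P_{21}$. This is the same as the previous case, with $b$ in place of $a$.
\item The site is within $O(L)$ of $a$ or $b$. Then $z$ is far above or far below both the site and $\mathsf l$, and it is wired or free accordingly.
\end{itemize}

\emph{Step 4: the probability.} The two values of $u\cdot X$ have changed by $O(\log n)$, and the total length has grown by at most $O(\log n)$. Hence Lemma~\ref{lem:cut} and the gluing estimate give
\[\sum_{(\eta^+,\eta^-)\mapsto(\zeta,\zeta')}\P_\theta(\eta^+)\P_\theta(\eta^-)\le\poly\,\P_\theta(\zeta)\P_\theta(\zeta')\,.\]
Summing over $(\zeta,\zeta')$ shows that the bridges $\zeta$ obtained have total probability at least $\ipoly$. Let $\cG$ consist of those that are $\rho$-good, with $\rho$ given by Lemma~\ref{lem:good} for a large enough $K$. Good bridges have diameter $O(n)$, which completes the proof.
\end{proof}

\section{Polynomial mixing with symmetry-breaking boundary}

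\subsection{A criterion for the spectral gap}
Let $E$ be the edge set of $\Lambda=\Lambda_n$. Let $W$ be the set of edges outside $E$ that are incident to wired vertices, together with the path at distance one from the wired arc that joins their outer endpoints. Let $F$ be the set of edges outside $E$ that are incident to free vertices.

Call an FK measure \emph{upper} if $W$ is frozen open and no edge of $E$ is frozen closed. Call it \emph{lower} if $F$ is frozen closed and no edge of $E$ is frozen open. Call it \emph{admissible} if it becomes upper or lower after freezing $O(\log n)$ further edges outside $E$.

The semigroup of $\cL_\pi$ preserves increasing functions, and these span all functions. So some increasing $f_0$ has a nonzero projection on the eigenspace of $-\lambda$. This projection equals $\lim_{t\to\infty}e^{\lambda t}(e^{t\cL_\pi}f_0-\pi(f_0))$, so it is increasing. Normalizing it, we obtain an increasing function $f$ of $\omega|_E$ with
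\[\cL_\pi f=-\lambda f\,,\qquad f(\text{all open})-f(\text{all closed})=1\,,\qquad|f|\le1\,.\]

\begin{lemma}\label{lem:dirichlet}
Every admissible $\nu$ satisfies $\cE_\nu(f)\le\poly\lambda$.
\end{lemma}

\begin{proof}
Let $\nu$ be upper. For an active $e\in E$, the probability $c_e(\omega)$ is at least as large under $\nu$ as under $\pi$. A frozen $e\in E$ is open, so it contributes a nonpositive term to $\cL_\pi f$ and nothing to $\cL_\nu f$. Hence $\cL_\nu f\ge\cL_\pi f\ge-\lambda$ on the support of $\nu$. As $\nu(\cL_\nu f)=0$, we get $\nu(|\cL_\nu f|)\le2\lambda$. Therefore
\[\cE_\nu(f)=-\nu(f\cL_\nu f)\le2\lambda\,.\]
For lower $\nu$ the same argument applies with $\cL_\nu f\le\lambda$. Finally, freezing $O(\log n)$ edges outside $E$ changes the marginal on $E$, and hence $\cE_\nu(f)$, by a factor $\poly$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Suppose there is a random sequence of compatible pairs $(\nu_j,\gamma_j)_{j=0}^J$, with $J\le\poly$, that has the following properties.
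\begin{enumerate}[(1)]
\item The $\nu_j$ belong to a deterministic family of $\poly$ admissible measures, each with $\poly$ active edges, and $\gamma_j$ meets an active edge. The set $E$ is frozen open in $\nu_0$ and frozen closed in $\nu_J$.
\item Each pair $(\nu,\gamma)$ appears in the sequence with probability at most $\poly\nu(\gamma)$.
\item Each step is of one of three kinds:
\begin{itemize}
\item $\nu$ is unchanged, and $\gamma$ changes within a box of radius $O(\log n)$;
\item $\gamma$ is unchanged, and one unprescribed edge is frozen or released;
\item the types of all edges within distance $n/4$ of $\Lambda$ are unchanged.
\end{itemize}
\end{enumerate}
Then $\lambda\ge\ipoly$.
\end{proposition}

\begin{proof}
Let $\mu_j=\nu_j(\cdot\mid\gamma_j)$, so that $\mu_0(f)-\mu_J(f)=1$. By Lemma~\ref{lem:cond}(c), steps of the third kind change $\mu_j(f)$ by $o(1)$ in total.

Consider a step of one of the first two kinds. By the same lemma, there is a box $B$ of radius $O(\log n)$ such that $\mu_j$ and $\mu_{j+1}$ can be coupled to agree outside $B$, except with probability $1/(10J)$. Let $\nu$ be whichever of $\nu_j,\nu_{j+1}$ has more active edges, and set
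\[h_{\nu,B}=\big|f-\nu(f\mid\omega|_{B^c})\big|\,.\]
Then
\[|\mu_j(f)-\mu_{j+1}(f)|\le\mu_j(h_{\nu,B})+\mu_{j+1}(h_{\nu,B})+\frac1{10J}\,.\]
By finite energy, each of $\mu_j,\mu_{j+1}$ is at most $C\nu(\cdot\mid\gamma)$ for a pair $(\nu,\gamma)$ appearing in the sequence. Sum over $j$, take expectations and use (2):
\[\frac12\le\poly\sum_{\nu,B}\sum_\gamma\nu(\gamma)\,\nu(h_{\nu,B}\mid\gamma)\le\poly\sum_{\nu,B}\nu(h_{\nu,B})\,.\]
The last inequality holds because a configuration has at most $\poly$ loops meeting active edges. Only boxes $B$ that meet $E$ contribute, so the last sum has $\poly$ terms. By Cauchy--Schwarz, \eqref{eq:local} and Lemma~\ref{lem:dirichlet}, each is at most $\poly\sqrt\lambda$.
\end{proof}

\subsection{Dobrushin boundary conditions}

\subsubsection*{Sketch of proof}
We sample a bridge from $\cG$ and move it upward across $\Lambda$. While it is lower than the placement of Proposition~\ref{prop:family}, it avoids the wired arc, so we can keep $W$ open and work with upper measures. Once it is higher, it avoids the free arc, so we can keep $F$ closed and work with lower measures. Each unit step is made like closing a zipper: an initial part of the bridge has been raised, the rest has not, and the junction travels from left to right.

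\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:1}}}]
Changing the wiring of $O(1)$ vertices changes $\lambda$ by a bounded factor, so we may assume that the wired arc has distinct endpoints $a,b$. After a rotation, and possibly a reflection that exchanges the names of $a$ and $b$, we are in the setting of Proposition~\ref{prop:family}. Sample $\eta$ from $\P_\theta(\cdot\mid\cG)$, placed as in that proposition.

Choose $k_0=O(n)$ so that all of $\Lambda$ is above $\eta-k_0e_2$ and below $\eta+k_0e_2$, where $e_2=(0,1)$. Choose $H=O(n)$ so that the intermediate translates lie in the rows $[-H/3,H/3]$. Let $W^\circ$ and $F^\circ$ be $W$ and $F$ with the edges in large enough $O(\log n)$-neighborhoods of $a,b$ removed. Then $W^\circ$ is on the left of the completion of $\eta+ke_2$ for all $-k_0\le k\le0$, and $F^\circ$ is on its right for all $0\le k\le k_0$.

Each pair in our sequence has the form $(\nu,\bar\zeta)$. Here $\zeta\in\cB_H^{x,y}$ for some $x,y$, and $\nu$ is $\pi_H^{x,y}$ with some edges on the left of $\bar\zeta$ frozen open and some on its right frozen closed. By Lemma~\ref{lem:cond}(b) and~\eqref{eq:dom},
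\begin{equation}\label{eq:likely}
\nu(\bar\zeta)\ge\ipoly\,\P_\theta(\zeta)\,.
\end{equation}
Start with $\zeta=\eta-k_0e_2$ and with $W^\circ\cup E$ frozen open. Then do the following, freezing and releasing edges one at a time in a fixed order:
\begin{enumerate}[(I)]
\item release $E$;
\item raise the bridge to $\eta$;
\item freeze $F^\circ$ closed;
\item release $W^\circ$;
\item raise the bridge to $\eta+k_0e_2$;
\item freeze $E$ closed.
\end{enumerate}
Up to $O(\log n)$ edges outside $E$, the measures are upper in (I)--(III) and lower in (IV)--(VI).

It remains to describe how to pass from a translate of $\eta$, again denoted $\eta$, to $\eta+e_2$. Let $\eta(t)$ be its $t$-th site. Let $t_-$ be its first time in column $-\lfloor n/2\rfloor$, and $t_+$ its last time in column $\lceil3n/2\rceil$. Put $r=\kappa(R+2)+\rho$. For $t_-\le t\le t_+$, let $\alpha_t$ and $\beta_t$ be the cores of $\eta$ before and after the box $B_t=B(\eta(t),r)$.

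By goodness, both cores are nonempty, the deleted arc has diameter $O(r)$, and $\dist(\alpha_t,\beta_t)\ge R+2$. Let $\eta^t$ consist of $\alpha_t+e_2$, a connector, and $\beta_t$. The connector runs from the raised copy of the first deleted medial edge to the last deleted one. It follows a monotone path whose interior sites lie in $B_t\cap(B_t+e_2)$. These sites are not used by $\alpha_t+e_2$ or $\beta_t$, and neither are the two end sites, since the cores are far apart. So $\eta^t$ is a bridge.

We pass through
\[\eta,\ \eta^{t_-},\ \eta^{t_-+1},\ \dots,\ \eta^{t_+},\ \eta+e_2\,.\]
The first and last of these steps change the bridge, and a marked point of the rectangle, only at distance greater than $n/3$ from $\Lambda$. They are of the third kind. The bridges $\eta^t$ and $\eta^{t+1}$ coincide outside $B(\eta(t),Cr)$, so the other steps are of the first kind.

The connector in $\eta^t$ may run into the frozen set $W^\circ$ or $F^\circ$. However, it uses only columns visited by the deleted arc. So a vertex that is above (resp.\ below) both $\eta$ and $\eta+e_2$, and lies outside $B(\eta(t),Cr)$, is also above (resp.\ below) $\eta^t$. Before moving to $\eta^t$ we therefore release the $O(\log n)$ edges of the frozen set near $\eta(t)$. After the move, we refreeze the previously released edges that are not near $\eta(t)$. All pairs are then compatible and all measures are admissible. There are $\poly$ possible measures, since a set of $O(\log n)$ edges has $\poly$ subsets.

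Finally we check condition (2) of Proposition~\ref{prop:criterion}. By~\eqref{eq:likely}, it suffices to show that each bridge $\zeta$ is used with probability at most $\poly\P_\theta(\zeta)$. For translates of $\eta$ this follows from $\P_\theta(\cG)\ge\ipoly$. If $\zeta=\eta^t$, then $\zeta$ determines $\alpha_t$, $\beta_t$ and $B_t$ up to $\poly$ choices. For each choice, Lemma~\ref{lem:cores} and~\eqref{eq:w1}--\eqref{eq:w2} bound the total weight of the corresponding $\eta$ by
\[\poly w(\alpha_t)w(\beta_t)=\poly w(\zeta)\,.\]
Since $X(\zeta)=X(\eta)-e_2$ and $|\zeta|\le|\eta|+O(\log n)$, the same bound holds with $\P_\theta$ in place of $w$. Proposition~\ref{prop:criterion} now gives~\eqref{eq:goal}.
\end{proof}

\subsection{Polynomial mixing on cylinders}
We now work on the tube $(\Z/n\Z)\times\Z$, and $\Lambda$ consists of its rows $0,\dots,n$. Frozen configurations are constant near each end of the tube. Connections are taken within the tube, so FK weights are again proportional to $\sqrt q^{\,\#\text{loops}}$. If both boundary circles of $\Lambda$ are red, we wire each of them separately. This changes weights by at most a factor $q$, and $\lambda$ by a bounded factor.

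Subsets of the tube do not embed in $\Z^2$, so~\eqref{eq:decay} needs a new proof.

\begin{proposition}\label{prop:tube}
Let $q>4$ be an integer. If $A$ lies within $n^3$ consecutive rows of the tube, then~\eqref{eq:decay} and its dual hold with right-hand side $Ce^{-c\min(r,n)}$.
\end{proposition}

\begin{proof}
Let $L=\lfloor\epsilon n\rfloor$ for a small constant $\epsilon$, and let $M$ be a multiple of $6L$ of order $n^4$. Let $\phi_{n,M}$ be the FK measure on the torus with $n$ columns and $M$ rows.

\emph{Step 1: a chessboard estimate.} Let $\cA$ be an event depending on the edges of a vertical slab of width $L'$, excluding the edges in its two boundary columns. Let $2j\le n/L'$. On the torus of width $n'=2jL'$, let $\cA'$ be the event that $\cA$ and its successive reflections occur in the $2j$ slabs. We claim that
\begin{equation}\label{eq:chess}
\phi_{n,M}(\cA)^{2j}\le q^M\phi_{n',M}(\cA')\,,
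\end{equation}
and that the factor $q^M$ can be omitted if $n'=n$.

Let $T$ be the symmetric column-to-column transfer matrix of the Potts model. It is positive semidefinite, of dimension $q^M$. Let $T_\cA$ be obtained from $T^{L'}$ by weighting each coloring of the slab with the conditional probability of $\cA$ under the Edwards--Sokal coupling. H\"older's inequality for Schatten norms, and their monotonicity in the index, give
\[\phi_{n,M}(\cA)=\frac{\Tr(T_\cA T^{n-L'})}{\Tr T^n}\le\frac{\|T_\cA\|_{n/L'}}{(\Tr T^n)^{L'/n}}\le\frac{\|T_\cA\|_{2j}}{(\Tr T^n)^{L'/n}}\,.\]
Now $\|T_\cA\|_{2j}^{2j}=\Tr(T_\cA T_\cA^{\top})^j=\phi_{n',M}(\cA')\Tr T^{n'}$, and $\Tr T^{n'}\le q^M(\Tr T^n)^{n'/n}$. This proves the claim.

\emph{Step 2: all loops on the torus are small.} If some loop has diameter at least $3L$, then some $L\times3L$ or $3L\times L$ block is crossed the short way by both an open path and a dual path. We may take these paths to avoid the edges in the boundary of the block. Fix the block and the endpoints of the paths, for which there are $\poly$ choices, and call the resulting event $\cA$.

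Apply~\eqref{eq:chess} vertically, with no loss, and then horizontally, with $n'\in[n/2,n]$. This gives
\[\phi_{n,M}(\cA)^m\le q^M\phi_{n',M}(\cA'')\,,\]
where $m$ is the number of blocks, of order $nM/L^2$, and $\cA''$ is the event that a reflected copy of $\cA$ occurs in every block.

On $\cA''$ the open paths join into circuits, one for each row of blocks or one for each column. The dual paths do too, once we close $O(m)$ edges on block boundaries. Now open all edges along one horizontal and one vertical line of the block grid. These changes cost $e^{CM}$, and conditioning on the two open lines leaves a wired measure on a planar rectangle. The open crossings separate the dual crossings in alternate rows (or columns). These therefore lie in distinct dual clusters, at prescribed locations, of total diameter at least $cnM/L$. Revealing the clusters one at a time and using~\eqref{eq:decay}, we get
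\[\phi_{n',M}(\cA'')\le e^{CM-cnM/L}\,.\]
For $\epsilon$ small this yields $\phi_{n,M}(\cA)\le e^{-cn}$.

If all loops have diameter less than $3L$, the region outside them is a single open or dual cluster. So with probability $1-e^{-cn}$, either all dual clusters or all open clusters have diameter at most $4L$. On the torus, the law of the dual configuration has bounded density with respect to the FK measure~\cite{BD}. Hence the first alternative has probability at least $c$.

\emph{Step 3: from the torus to the tube.} Embed $A$ in the torus, and reveal the dual clusters meeting a row of faces far from $A$. Let $U$ be the event that they all have diameter at most $4L$, so that $\phi_{n,M}(U)\ge c$. On $U$ there is an open circuit winding around the torus. Moreover, the unrevealed edges have, up to a factor $q$, the law $\pi^1_{A'}$ on the tube for some $A'\supset A$. By monotonicity and Step~2,
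\[\pi_A^1(\text{some dual cluster has diameter}>4L)\le Ce^{-cn}\,.\]
This settles the case $r>4L$. For smaller $r$, reveal the dual clusters that meet the complement of the box of radius $n/5$ about the given face. Except with probability $Ce^{-cn}$ they do not contain that face. Its cluster is then governed by a planar wired measure, to which~\eqref{eq:decay} applies. The dual statement follows by self-duality of the tube.
\end{proof}

With Proposition~\ref{prop:tube} in place of~\eqref{eq:decay}, the proofs of~\eqref{eq:couple}, Lemma~\ref{lem:cond} and Proposition~\ref{prop:criterion} apply on the tube, with additional errors $\poly e^{-cn}$. So does that of Lemma~\ref{lem:collar}. There are now no side walls, so $|\log Y_j|\le Cn$ and the factor $e^{O(k)}$ disappears. The bound becomes $e^{-Ckn/h}(1-Cne^{-c\min(k,n)})$, for a circuit around the tube.

Define $w(S)$ on the tube as before, computing $G(e,S)$ from the part of $S$ in the planar box $B(e,n/5)$. By~\eqref{eq:couple}, this truncation changes the terms of~\eqref{eq:formula} by $O(e^{-cn})$. So~\eqref{eq:w1}--\eqref{eq:w2} hold for sets of polynomial size, up to negligible errors. Also, $\nu(\gamma)$ is proportional to $w(\gamma)$, up to bounded factors, over compatible closed trails that wind once eastward at distance at least $R$ from the frozen edges.

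\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:2}}}]
If both boundary circles are free, we use the argument for two wired circles with open and closed edges exchanged. So we may assume that the top circle is wired. If the bottom circle is free, let $h=n$ and $k_*=2R$. If it is wired, let $h=n^2$ and $k_*=4n$; in this case $F$ is empty and $W$ has one component for each circle.

Let $\sT_k$ be the FK measure in which the edges within rows $k,\dots,k+h$ are active, those above are open, and those below are closed. Let $\Gamma$ be the set of closed trails that wind once eastward and stay at least $k_*-1$ rows inside the active region of $\sT_0$. Apply Lemma~\ref{lem:collar} to the lower half of that region, and its dual to the upper half. With probability at least $\ipoly$ there is a dual circuit near the bottom and an open circuit near the top, and then a loop from $\Gamma$ lies between them. Hence
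\[\ipoly\le\sum_{\gamma\in\Gamma}\sT_0(\gamma)\le\poly\,.\]

Call $\gamma\in\Gamma$ \emph{good} if, for every box of radius $r\le\log^2n$ that it visits, all but one of its excursions outside the box have diameter at most $\kappa r+\rho$. Close each excursion by a connector along a monotone path in the box. The winding numbers of the resulting trails lie in $\{0,\pm1\}$ and sum to $1$, so one of these trails, $\gamma'$, belongs to $\Gamma$. Impose the prescriptions of its connector. If $\gamma$ fails to be good for this box, we obtain a configuration containing $\gamma'$ and another loop of diameter greater than $\kappa r+\rho$. As in Lemma~\ref{lem:good}, for suitable $\kappa$ and $\rho=O(\log n)$, the trails that are not good carry at most half of the sum above. Sample a good $\gamma$ with probability proportional to $\sT_0(\gamma)$.

We raise $\gamma$ by a zipper with two junctions. Let $r$ be a large constant multiple of $R+\rho$, and fix a site $z_0$ of $\gamma$. Let $z$ run along the long excursion of $\gamma$ outside $B(z_0,20\kappa r)$. For each of the boxes $B(z_0,r)$ and $B(z,r)$, delete the complement of its long excursion. By goodness, the two deleted arcs have diameter $O(r)$ and are disjoint. The two remaining cores are at distance at least $R+2$: otherwise one of the two arcs joining a pair of nearby points would have diameter less than $r$, whereas each of these arcs contains $z_0$ or $z$.

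Raise the core that runs from $z_0$ to $z$, and reconnect at both boxes as in the proof of Theorem~\ref{thm:1}. As $z$ advances, this takes $\gamma$ to $\gamma+e_2$ by changes within boxes of radius $O(\log n)$. By the finite energy argument of Lemma~\ref{lem:cores}, and the properties of $w$ noted above, each closed trail $\zeta$ occurs along the way with probability at most $\poly\sT_0(\zeta)$.

To pass from $(\sT_k,\gamma+ke_2)$ to $(\sT_{k+1},\gamma+(k+1)e_2)$, first run the zipper under $\sT_k$. Then close and freeze the edges that are active only in $\sT_k$. Finally release those that are active only in $\sT_{k+1}$. Each intermediate measure arises from $\sT_k$ or $\sT_{k+1}$ by freezing edges as in Lemma~\ref{lem:cond}(b). So condition (2) of Proposition~\ref{prop:criterion} holds.

If the bottom circle is free, let $k$ run from $-n-1$ to $n+1$. The measures are upper until $k$ reaches $0$, and lower afterwards.

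If the bottom circle is wired, start from the $k$ for which the highest site of $\gamma+ke_2$ is in row $-4$. By the choice of $k_*$, the edges of $E\cup W$ are then active in $\sT_k$ and lie on the left of the trail. Begin with them frozen open. Release $E$, through upper measures, and then release $W$, through lower measures. Then increase $k$ to $n+1$. No edge of $E$ is frozen open during this last stage, so the measures remain lower.

In both cases $E$ is frozen open at the start and frozen closed at the end. Proposition~\ref{prop:criterion} gives~\eqref{eq:goal}.
\end{proof}

\section{A polynomial lower bound}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:3}}}]
Run a stationary Swendsen--Wang chain on the box $\Lambda_n$ with all-red or all-free boundary conditions, and let $\omega'_t$ be the edge configurations it generates. Let $d=\lceil C\log n\rceil$. By~\eqref{eq:decay}, with probability $1-o(1)$ no $\omega'_t$ with $t\le n$ has a dual cluster (in the red case) or an open cluster (in the free case) of diameter at least $d$. Start the chain of interest from the same colors away from the boundary, and let $\omega_t$ be its edge configurations. Let $B_r$ be the central box of radius $r$.

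Suppose $\omega_t=\omega'_t$ on $B_r$. In the red case, the annulus $B_r\setminus B_{r-2d}$ contains an open circuit. In the free case, no open path crosses it. In both cases $\omega_t$ and $\omega'_t$ induce the same partition of $B_{r-2d}$ into clusters, and at most one of these clusters is attached to the boundary. So the pattern of equalities among the new colors in $B_{r-2d}$ has the same law in both chains. We can therefore couple them so that $\omega_{t+1}=\omega'_{t+1}$ on $B_{r-2d}$.

It follows that at time $t=\lfloor n/(16d)\rfloor$, the box $B_{n/4}$ has an open crossing with probability $1-o(1)$ from the ordered start, and with probability $o(1)$ from the disordered start. The laws of the colorings that generate $\omega_t$ from the two starts are thus at total variation distance $1-o(1)$. Hence $\tmix\ge t-1$.
\end{proof}

\end{document}
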